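\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmI}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fH}{\mathfrak H}
\newcommand{\LG}{{}^L G}
\newcommand{\hG}{\widehat G}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Van}{Van}
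\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\IC}{IC}

\begin{document}
\title[Independence of $\ell$ for the Langlands parametrization]
{Independence of $\ell$ for the Langlands parametrization over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that V.~Lafforgue's decomposition of cusp forms over a global
function field is defined over $\Qb$ and is independent of $\ell$, for
every connected reductive group and every level.  The parameters
attached to a summand at different primes correspond under Drinfeld's
comparison isomorphism.  The proof expresses averages of excursion
operators through pairings of algebraic cycles involving an inverse
Lefschetz operator.  We show that these pairings are rational by
extracting square roots geometrically and applying class field theory.
\end{abstract}

\maketitle

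\section*{Introduction}
Let $G$ be a connected reductive group over the function field $F$ of a
curve over $\mathbb F_q$, of characteristic $p$.  V.~Lafforgue decomposed
the cusp forms on $G$ according to Langlands parameters.  His construction
uses $\ell$-adic cohomology, and he conjectured that the outcome is
defined over $\Qb$ and does not depend on $\ell$
\cite[Conj.~12.12]{VL18}, \cite[Section~10]{VLicm}.  We prove these
assertions.  The group need not be split, and the level and the
characteristic are arbitrary.

The geometric basis of the proof is Theorem~\ref{thm:rational}.  On a
smooth projective variety over $\overline{\mathbb F}_p$, pair an algebraic
class with the inverse Lefschetz image of another one.  The result is a
rational number, the same in all $\ell$-adic theories and in crystalline
cohomology.  To prove this, we transport the determinant of vanishing
cohomology along a family of hypersurfaces.  This produces square roots in
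a ring of adeles containing the pairings, and class field theory then
forces that ring to be $\Q$.

Fix a level, a cocompact lattice $\Xi$ in the adelic quotient of the
centre, and $\sqrt q\in\Qb$.  Let $\cA$ be the finite-dimensional space of
$\Qb$-valued $\Xi$-invariant cusp forms of this level.  As in
\cite[Section~12]{VL18}, it includes the inner forms indexed by
$\ker^1(F,G)$.  For every embedding $\lambda\colon\Qb\to\Qb_\ell$ with
$\ell\ne p$, Lafforgue's decomposition reads
\begin{equation}\label{eq:laf}
 \cA\otimes_\lambda\Qb_\ell=\bigoplus_\sigma\fH_\sigma .
\end{equation}
Here $\sigma$ runs over $\hG$-conjugacy classes of semisimple parameters
$\Pi=\pi_1(U)\to\LG(\Qb_\ell)$, for a small enough open subset $U$ of the
curve.  Drinfeld \cite{Dr18} has canonically identified the
pro-semisimple completions of $\Pi$ for different $\lambda$.  This allows
one to compare parameters; see Section~\ref{sec:excursion}.

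\begin{thmI}\label{main}
There is a decomposition $\cA=\bigoplus_i\fH_i$ over $\Qb$ with the
following properties.
\begin{enumerate}
\item For every $\lambda$, the spaces $\fH_i\otimes_\lambda\Qb_\ell$ are
exactly the nonzero summands of \eqref{eq:laf}.
\item Let $\sigma_{i,\lambda}$ be the parameter of
$\fH_i\otimes_\lambda\Qb_\ell$.  For all $\lambda$ and $\lambda'$,
Drinfeld's isomorphism carries $\sigma_{i,\lambda}$ to a $\hG$-conjugate
of $\sigma_{i,\lambda'}$.
\end{enumerate}
\end{thmI}

In particular, the parameters attached to a cuspidal representation, and
their multiplicities, are independent of $\ell$.  Lafforgue also predicts
that the parameters come from motives.  Part~(2) is the compatibility that
this prediction requires.  The further requirement that Frobenius
eigenvalues be Weil numbers is not treated here
(Remark~\ref{rmk:motivic}).

For $\mathrm{GL}_n$, the theorem follows from L.~Lafforgue's
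correspondence \cite{LL02}.  Richarz--Scholbach \cite{RS20,RS21}
constructed intersection motives on stacks of shtukas and a motivic Satake
equivalence as steps towards the conjecture; we use their work.
Gaitsgory--Lin--Reeves \cite{GLR26} constructed a rational form of the
abstract excursion algebra, and Scholze \cite{Sch25} proved independence of
$\ell$ for the local parametrization.  The pairings in
Theorem~\ref{thm:rational} are degrees of motivated cycles in the sense of
Andr\'e \cite{An96}.  Reciprocity among the realizations of an orthogonal
motive was used, for a different purpose, by Ancona \cite{Anc21}.

Hecke operators are visibly rational, but they need not separate the
summands of \eqref{eq:laf}, as the examples of Blasius \cite{Bl94} show.
Example~\ref{ex:so8} recalls why part~(2) says more than the matching of
Frobenius conjugacy classes.

\section{Conventions and Lefschetz pairings}\label{sec:conventions}

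Put $k=\overline{\mathbb F}_p$.  A \emph{polarized variety} $(X,h)$ is a
connected smooth projective $k$-variety with an ample $\Q$-divisor class.
For a prime $v$, let $H^*_v$ be $v$-adic cohomology if $v\ne p$, and
rational crystalline cohomology if $v=p$.  We trivialize Tate twists over
$k$.  An \emph{algebraic class} is the family of realizations of a cycle
with rational coefficients.  When $v$ is omitted, a statement refers to all
$v$ at once.  Thus a number is \emph{rational} if all its components are
the same element of $\Q$.  The hyperplane class of a projective space is
denoted by $\xi$.

Cup product with $h$ is denoted by $L$ or $L_h$.  It satisfies hard
Lefschetz.  Characteristic polynomials of Frobenius and traces of algebraic
correspondences on each $H^i_v$ are rational and independent of $v$, and
the K\"unneth projectors are polynomials in Frobenius \cite{De80,KM74}.  We
write $\alpha_\pr$ for the primitive part of a class of middle degree.

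A \emph{Lefschetz pairing} is a number
$\langle\alpha,L^{-s}\beta\rangle$, where
$\alpha,\beta\in H^{\dim X+s}(X)$ are algebraic and $s\ge0$.  It belongs to
the ring $\mathbb A_f$ of finite adeles of $\Q$.  Indeed, its crystalline
component is fixed by Frobenius, and for almost all $\ell$ the
$\Z_\ell$-cohomology is torsion free and satisfies hard Lefschetz
\cite{Ga83}.

We write $\DM(S)$ for constructible motives with rational coefficients,
with their six operations \cite{CD19}.  For each $v$ there is a monoidal
realization $\DM(S)\to D_v(S)$ which respects these operations and computes
$H_v^*$.  For $v\ne p$, it is the $v$-adic realization \cite{CD16}.  For
$v=p$, we take modules over the rigid cohomology spectrum \cite{CD12},
\cite[Section~17.2]{CD19}.  The category $D_p(k)$ is the derived category
of vector spaces.  No $t$-structure on $D_p(S)$ will be needed.

We use the following form of Bertini's theorem.  Given a lisse
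$\ell$-adic sheaf on a smooth connected quasi-projective $k$-variety and
two points, a general complete intersection curve of large degree through
the points has the same monodromy image.  To see this, apply Bertini's
irreducibility theorem to the finite cover defined by the Frattini
quotient of that image.

A vector-valued function on a torsor under a group \emph{has a mean} if its
translates span a finite-dimensional semisimple representation.  Its
\emph{mean} is its invariant component.  This is a constant, and it is a
linear combination of values of the function.

\begin{lem}[Reduction to primitive classes]\label{lem:primitive}
Let $I$ be a graded space with a perfect pairing in total degree $2w$ and
a self-adjoint operator $h$ satisfying hard Lefschetz.  For
$\alpha,\beta\in I^{w+s}$,
\[
 \langle\alpha,L^{-s}\beta\rangle
 =\sum_{j\ge s,\ j\equiv s\,(2)}(-1)^j(j+1)
 \bigl\langle(\alpha\xi^{(j-s)/2})_\pr,(\beta\xi^{(j-s)/2})_\pr
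 \bigr\rangle_{I\otimes H^*(\PP^j)} .
\]
If $h\alpha=0$, only the term $j=s$ contributes.
\end{lem}
\begin{proof}
The primitive middle classes for $h+\xi$ are
$u^\sharp=\sum_i(-1)^ih^{j-i}u\,\xi^i$, with $u\in I^{w-j}$ primitive, and
$\langle u^\sharp,u'^\sharp\rangle=(-1)^j(j+1)\langle u,h^ju'\rangle$.
Write $\alpha=\sum_jh^{(j+s)/2}\alpha_j$ with $\alpha_j$ primitive.
Pairing with $u^\sharp$ gives
\[
 (\alpha\xi^{(j-s)/2})_\pr=(-1)^{(j-s)/2}\alpha_j^\sharp/(j+1).
\]
Both sides therefore equal $\sum_j\langle\alpha_j,h^j\beta_j\rangle$.
\end{proof}

Call a family of scalars $c=(c_v)$ a \emph{ratio} if there are a polarized
variety $(W,h)$, an integer $s\ge0$, and algebraic classes
$A,B\in H^{\dim W+s}(W)$ such that
\begin{equation}\label{eq:ratio}
 hA=0,\qquad \langle A,L^{-s}A\rangle\in\Q^\times,\qquad B=cA.
\end{equation}
Then $c=\langle B,L^{-s}A\rangle/\langle A,L^{-s}A\rangle$ lies in
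$\mathbb A_f$.  The first two conditions pass to exterior products, since
\[
 L^{s+s'}(L^{-s}A\otimes L^{-s'}A')=\tbinom{s+s'}{s}A\otimes A'.
\]
The classes $B\otimes A'+A\otimes B'$ and $B\otimes B'$ now show that the
ratios form a $\Q$-subalgebra $R\subset\mathbb A_f$.

\section{Determinants of vanishing cohomology}\label{sec:determinants}

Let $V$ be a connected smooth projective variety of dimension $2n+1\ge5$,
and let $H$ be a very ample divisor separating $2$-jets.  For smooth
$Y\in|H|$, there is an orthogonal decomposition
\[
 H^{2n}(Y)=H^{2n}(V)\oplus\Van(Y),\qquad N=\dim\Van(Y).
\]
We view exterior powers as spaces of antisymmetric tensors.  In this
section, monodromy refers to one fixed prime $\ell\ne p$.  The next
proposition is our source of ratios.

\begin{prop}[Transport of the determinant]\label{prop:transport}
Assume that $N\ge5$ and that the geometric monodromy group of $\Van$
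contains $\mathrm{SO}(N)$.  For $i=0,1$, let $Y_i\in|H|$ be smooth and let
$s_i\in\bigwedge^NH^{2n}(Y_i)$ be an algebraic class on $Y_i^N$ with no
component in $\bigwedge^NH^{2n}(V)$.  Let $\bar s_i$ be its component in
$\bigwedge^N\Van(Y_i)$.  If $\langle\bar s_1,\bar s_1\rangle\in\Q^\times$,
then
\[
 \langle\bar s_0,\bar s_0\rangle=c^2\langle\bar s_1,\bar s_1\rangle
 \qquad\text{for some }c\in R.
\]
\end{prop}

\begin{proof}
\emph{The family.}
Members of $|H|$ with a singularity other than an ordinary double point
have codimension at least two.  Choose a complete curve through $Y_0$ and
$Y_1$ which avoids them and has the full monodromy.  Its local monodromies
are finite, since the fibres have even dimension.  Pass to a finite cover
$T$ on which they are trivial and the monodromy group is $\mathrm{SO}(N)$.
After a further cover, the total space has, at each double point of a
fibre, a formal equation
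\[
 x_0(x_0-ut^e)+x_1y_1+\dots+x_ny_n=0,\qquad u\in k[[t]]^\times,\ e\ge1 .
\]
This holds also for $p=2$; see \cite[XV, Section~1.3]{SGA7}.

Blowing up the origin lowers $e$ by one.  Repeating this, we obtain a
smooth projective variety $\cY$ with maps $g\colon\cY\to T$ and
$\cY\to V$.  Let $E_a$ be the total transforms of the exceptional
quadrics.  Then
\[
 E_aE_{a'}=0\quad(a\ne a'),\qquad E_a^{2n+1}=2 .
\]
The fibres of $g$ are reduced with simple normal crossings.  Their singular
locus $\Sigma$ is a disjoint union of smooth quadrics $\Sigma_a$ of
dimension $2n-1$, namely the sections $t=0$ of the exceptional quadrics.
The linear sections of $\Sigma_a$ span its homology.  In the Chow group of
the fibre, they equal $\pm E_a^j$ for $2\le j\le2n+1$.

\emph{A dualizable motive.}
The motive $K=g_*\one\in\DM(T)$ is self-dual up to twist and shift.  Let
$i_a$ be the inclusion of the point $g(E_a)$.  The cycles $E_a^j$ define a
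map
\[
 S=\bigoplus_a\bigoplus_{j=1}^{2n}i_{a*}\one(-j)[-2j]\longrightarrow K.
\]
The pairing induced on $S$ is perfect.  Hence $K=S\oplus K^\flat$, with
$K^\flat$ self-dual.

The $\ell$-adic realization of $K^\flat$ is lisse.  Indeed, at a singular
fibre the specialization map is surjective, by the local invariant cycle
theorem \cite[3.6.1]{De80}.  The vanishing cycles form a constant sheaf of
rank one on $\Sigma$.  So the kernel has dimension
$\dim H^*(\Sigma_a)=2n$ for each $\Sigma_a$ in the fibre, and it is the
stalk of $S$.

It follows that $K^\flat$ is dualizable in $\DM(T)$.  To prove this,
consider $K^\vee\otimes K\to\mathcal Hom(K,K)$.  Up to twist and shift, it
is the direct image of the fundamental class map from $\one$ to the
dualizing motive on $\cY\times_T\cY$.  That map factors through
$\pi_*\one$, where $\pi$ is a small resolution whose exceptional locus is a
$\PP^1$-bundle over $\Sigma\times_T\Sigma$.  Quadrics are cellular, so the
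cone of $K^\vee\otimes K\to\mathcal Hom(K,K)$ has finite support and mixed
Tate stalks.  The analogous cone for $K^\flat$ is a direct summand with
zero $\ell$-adic realization.  It vanishes, since realization is
conservative on mixed Tate motives.

The $j$-fold fibre power of $\cY$ over $T$ is a toroidal embedding without
self-intersection.  Star subdivisions \cite{KKMS} give a projective
resolution $g_j\colon W_j\to T$.  It has an exceptional divisor $D_j$ which
is ample relative to the fibre power and lies over the locus where some
coordinate belongs to $\Sigma$.  Pullback gives a map
$(K^\flat)^{\otimes j}\to g_{j*}\one$.  Poincar\'e duality on $W_j$
restricts along it to the tensor power of the pairing on $K^\flat$, which
is perfect by dualizability.  Thus the map is split injective, and
$R\Gamma(T,(K^\flat)^{\otimes j})$ is a Chow motive.  In particular, the
character of the symmetric group on each $H^i_v(T,(K^\flat)^{\otimes j})$
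is independent of $v$.

\emph{The vanishing part.}
We now work in $D_v(T)$, for any $v$.  Let $f\in H^2(T)$ be the class of a
point.  Decompose $H^*(V)$ into Lefschetz strings $u,Hu,\dots,H^ju$, and
let $C$ be the span of all their terms except the last ones.  Regard $C$ as
a constant complex on $T$.  Pullback maps it to $K$, orthogonally to $S$.
The induced pairing is
\[
 B_0(x,y)=\int_Vxy\,(H+\delta f),
\]
where $\delta$ is the degree of $T\to|H|$.  It is perfect, because it is
perfect modulo the nilpotent class $f$.  We obtain an orthogonal
decomposition
\[
 K=S\oplus C\oplus\cV[-2n].
\]
Here $\cV$ is dualizable and self-dual, and its stalk at a smooth fibre $Y$
is $\Van(Y)$.  By induction on $j$, the character of the symmetric group on
$H^i_v(T,\cV^{\otimes j})$ is independent of $v$.  For $v=\ell$, the object
$\cV$ is a local system with monodromy group $\mathrm{SO}(N)$.  Hence, for
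every $v$,
\begin{equation}\label{eq:vanishing}
\begin{gathered}
 H^i(T,\textstyle\bigwedge^j\cV)=0\quad(i\ne1,\ 0<j<N),\\
 \dim H^0(T,\textstyle\bigwedge^N\cV)=1,\qquad
 H^*(T,\textstyle\bigwedge^{N+1}\cV\otimes\cV^\vee)=0 .
\end{gathered}
\end{equation}
The stalks of $\cV[-2n]$ are annihilated by the cycles defining $S$.  They
are also annihilated by zero-cycles, by orthogonality to the $2n$-th power
of $H$, which lies in $C$.  Consequently $\cV$ restricts to zero on
$\Sigma$.

Choose an ample class $\eta=H+f-\sum\epsilon_aE_a$ on $\cY$.  We claim that
it maps $\cV$ to $\cV[2]$.  We must check that $\cV$ is orthogonal to
$\eta S$ and $\eta C$.  The first assertion follows from
$\eta E_a^j=-\epsilon_aE_a^{j+1}$.  For $x\in C$, the class $E_ax$ is a
multiple of $E_a$, so only $Hx$ needs attention.  Modulo $C$, it is a sum
of last terms $H^ju$ with $j\ge1$.  Pairing with such a term is an element
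of $H^{j+1}(T,\cV^\vee)$, which is zero by \eqref{eq:vanishing}.

Write the trace of $\eta$ on $\cV$ as $\tau f$.  The number $\tau$ is
rational.  Indeed, the trace of the block of $\eta$ on $K^\flat$ comes from
$\operatorname{Pic}(T)_\Q$.  The block on $C$ is $B_0^{-1}B_1$, where
$B_1(x,y)=\int_Vxy\,(H+\delta f)(H+f)$.  On each string, this operator is a
matrix over $\Q[f]$ depending only on $\delta$ and the length of the
string.

\emph{The determinant class.}
Put $W=W_N$, of dimension $2nN+1$, and polarize it by
$h=\sum_i\eta_i+\epsilon D_N$.  Here $\eta_i$ is pulled back from the
$i$-th factor.  Let $\tilde s\in H_v^{2nN}(W)$ generate
$H^0(T,\bigwedge^N\cV)$.  Since $\cV$ restricts to zero on $\Sigma$, we
have $D_N\tilde s=0$.

Let $\mathsf a_j$ denote the antisymmetrizer on $\cV^{\otimes j}$.  The
partial trace of $(N+1)\eta_{N+1}\mathsf a_{N+1}$ over the last factor is
$(\tau f-\sum_{i\le N}\eta_i)\mathsf a_N$.  This map factors through
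$\bigwedge^{N+1}\cV\otimes\cV^\vee$, so it is zero on cohomology.
Therefore
\[
 h\tilde s=\tau f\tilde s .
\]
Hard Lefschetz gives $\tau\ne0$ and $f\tilde s\ne0$.  Thus $\tilde s$ is
nonzero on each smooth fibre, and we can write
$\bar s_i=\mu_i\tilde s|_{Y_i^N}$.

Let $A_i$ be the direct image of $s_i$ under $Y_i^N\to W$.  It is an
algebraic class.  The components of $s_i$ other than $\bar s_i$ are sent to
sums of copies of $H^2(T,\bigwedge^j\cV)$ with $0<j<N$, and these groups
vanish.  Hence $A_i=\mu_if\tilde s$, and
\[
 hA_i=0,\qquad
 \langle A_i,L^{-1}A_i\rangle=\tau^{-1}\langle\bar s_i,\bar s_i\rangle .
\]
So $c=\mu_0/\mu_1$ satisfies \eqref{eq:ratio} with $A=A_1$ and $B=A_0$.
The last formula gives the required identity.
\end{proof}

We next construct classes to which the proposition applies.  Let $(X,h)$
have dimension $2n\ge4$, with $h$ very ample, and let $Z_0,\dots,Z_r$ be
smooth connected subvarieties of dimension $n$.  Fix $m\ge8$ so large that
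each $\mathcal I_{Z_a}(m-8)$ is globally generated, each integer
\[
 e_a=\int_{Z_a}c(N_{Z_a/X})(1+mh)^{-1}
\]
has sign $(-1)^n$, and $\int_Xc(T_X)(1+mh)^{-2}\ge2$.  Put
\[
 V=X\times\PP^1,\qquad H=mh+M\xi .
\]
The last integral is the coefficient of $M$ in the Euler characteristic of
a smooth member of $|H|$.  Hence $N\ge2M-O(1)$ as $M\to\infty$.

Let $\Gamma$ be the union of $b\le M-8$ subvarieties
$\Gamma_i=Z_{a(i)}\times\{x_i\}$, where the points $x_i$ are distinct.  The
sheaf $\mathcal I_\Gamma(H-8h-8\xi)$ is globally generated.  So the
hypersurfaces containing $\Gamma$ separate any eight points outside
$\Gamma$, and they embed the blow-up $\widetilde V$ of $\Gamma$.  A general
one is smooth, also along $\Gamma$, because
$\operatorname{codim}\Gamma>\dim\Gamma$.  For smooth $Y\supset\Gamma$, let
$z_i\in\Van(Y)$ be the projection of $[\Gamma_i]$, and let
$\Van_\Gamma(Y)\subset\Van(Y)$ be the orthogonal complement of the $z_i$.

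\begin{lem}[Hypersurfaces through cycles]\label{lem:hypersurfaces}
Put $d=N-b$.
\begin{enumerate}
\item We have
$\langle z_i,z_j\rangle=e_{a(i)}\delta_{ij}
-M^{-1}\langle[Z_{a(i)}]_\pr,[Z_{a(j)}]_\pr\rangle$.
This matrix is invertible, and the entries of its inverse are Lefschetz
pairings.
\item If $d\ge5$, the geometric monodromy group of $\Van_\Gamma$ contains
$\mathrm{SO}(d)$.
\item If moreover $d$ is even, there are a smooth $Y\supset\Gamma$ and an
algebraic class $\omega\in\bigwedge^2\Van_\Gamma(Y)$ such that
$\langle\omega^{d/2},\omega^{d/2}\rangle\in\Q_{>0}$.
\end{enumerate}
\end{lem}

\begin{proof}
The self-intersection of $\Gamma_i$ on $Y$ is $e_{a(i)}$.  If
$[Z]=[Z]_\pr+hy$, then
\[
 L_H^{-1}([Z]\xi)=[Z]_\pr/M+y\xi/m .
\]
This gives the formula in (1).

To invert the matrix, let $E_i\subset\widetilde V$ be the exceptional
divisor over $\Gamma_i$, and let $\phi_i$ be the class of a fibre $\PP^n$
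of $E_i\to\Gamma_i$.  The strict transform
$\widetilde Y=\operatorname{Bl}_\Gamma Y$ is ample.  Put
$u_i=L_{\widetilde Y}^{-1}\phi_i$, and let $w_i\in H^{2n}(Y)$ be the direct
image of $u_i|_{\widetilde Y}$.  The blow-up formula shows that
$w_i\equiv-\sum_j\langle u_i,\phi_j\rangle[\Gamma_j]$ modulo $H^{2n}(V)$.
Since $\phi_i$ is contracted in $V$, the class $w_i$ is orthogonal to
$H^{2n}(V)$.  Thus $w_i=-\sum_j\langle u_i,\phi_j\rangle z_j$.

Let $\zeta$ be the relative hyperplane class on $E_j$.  By the excess
intersection formula, the pullback of $[\Gamma_j]$ to $\widetilde Y$ is the
restriction of a class $y_j$ on $\widetilde V$, namely the direct image
from $E_j$ of the codimension $n-1$ part of
$c(N_{\Gamma_j/Y})(1-\zeta)^{-1}$.  Hence
$\langle w_i,z_j\rangle=\langle\phi_i,y_j\rangle=-\delta_{ij}$.  The
inverse matrix is therefore $(\langle u_i,\phi_j\rangle)$.

For (2), we use the method of moments of Katz \cite{Ka04}.  Take a large
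field $\mathbb F_Q$ over which the data are defined.  For
$P\in H^0(\mathcal I_\Gamma(H))$ defined over $\mathbb F_Q$, put
\[
 \Theta(P)=\sum_{x\in(V\setminus\Gamma)(\mathbb F_Q)}
 \bigl(1_{P(x)=0}-Q^{-1}\bigr).
\]
The summands have average zero, and any eight of them are independent.  So
the average of $(\Theta/Q^n)^8$ tends to $105$, the number of pairings of
eight objects.  If $P$ defines a smooth $Y$, the image of $H^*(V)$
contributes $\#V(\mathbb F_Q)/Q+O(Q^{n-1/2})$ to $\#Y(\mathbb F_Q)$.  The
$z_i$ contribute $bQ^n=\#\Gamma(\mathbb F_Q)+O(Q^{n-1/2})$.  The trace of
Frobenius on $\Van_\Gamma(Y)$ is thus $\Theta(P)+O(Q^{n-1/2})$.

By \cite{De80}, the geometric monodromy group is reductive and has at most
$105$ independent invariants in the eighth tensor power.  For $d\ge5$, a
reductive subgroup of $\mathrm O(d)$ with this property contains
$\mathrm{SO}(d)$ \cite[Thm.~1.4]{GT05}.

For (3), choose a geometric monodromy element with no eigenvalue $\pm1$ on
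$\Van_\Gamma$.  It acts trivially on $H^{2n}(V)$.  Chebotarev's theorem now
gives a $Y$ over a finite field whose normalized Frobenius $\varphi$ on
$\Van_\Gamma(Y)$ has no eigenvalue $\pm1$ and none in common with
$H^{2n}(V)$.  Its characteristic polynomial is rational and independent of
$v$.  Hence the operator $\varphi-\varphi^{-1}$ on $\Van_\Gamma(Y)$,
extended by zero, is a rational polynomial in Frobenius.  It is skew, so it
defines an algebraic class $\omega\in\bigwedge^2\Van_\Gamma(Y)$.  By the
Pfaffian identity, $\langle\omega^{d/2},\omega^{d/2}\rangle$ is a positive
rational multiple of $\det(\varphi-\varphi^{-1})$.  This rational number is
the product of the $|\alpha-\bar\alpha|^2$ over the pairs of eigenvalues
$\alpha,\bar\alpha$ of $\varphi$, so it is positive.
\end{proof}

\begin{prop}[Square roots]\label{prop:roots}
Let $(X,h)$ be a polarized variety of dimension $2n$.  Let
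$\beta_1,\dots,\beta_r\in H^{2n}(X)$ be algebraic classes whose primitive
parts span at most a line in each $H^{2n}_v(X)$.  For all sufficiently
small rational $t_a\ge0$, the number
\[
 D=1-(-1)^n\sum_at_a\langle\beta_{a,\pr},\beta_{a,\pr}\rangle
\]
lies in $\Q_{>0}\,c^2$ for some $c\in R$.  It is invertible, and its
inverse is a rational polynomial in Lefschetz pairings.
\end{prop}

\begin{proof}
We may assume that $h$ is very ample.  We may also assume $n\ge2$, after
multiplying $X$ by copies of $\PP^1\times\PP^1$ and the $\beta_a$ by the
difference of the rulings on each copy.

Kleiman's smoothing theorem \cite[Section~5]{Kl69} gives smooth subvarieties
$Z_a$ with $[Z_a]\equiv q_a\beta_a$ modulo $\Q h^n$, where
$q_a\in\Q^\times$.  They are degeneracy loci of sufficiently positive vector
bundles, and are therefore connected \cite{FL81}.  Let $Z_0$ be a smooth
complete intersection of dimension $n$, so that $[Z_0]_\pr=0$.

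Fix $m$ as above.  Assume that $\sum t_a|e_a|q_a^{-2}\le1/2$, and take $M$
large and divisible.  Let $\Gamma$ consist of $Mt_a|e_a|q_a^{-2}$ copies of
$Z_a$ for each $a\ge1$, and of at most one copy of $Z_0$, chosen so that
$d=N-b$ is even.  With $Y$ and $\omega$ as in
Lemma~\ref{lem:hypersurfaces}(3), put
\[
 s_0=[\Gamma_1]\wedge\dots\wedge[\Gamma_b]\wedge\omega^{d/2}.
\]
Then $\langle\bar s_0,\bar s_0\rangle$ is a positive rational multiple of
$\det\langle z_i,z_j\rangle$.  This matrix is diagonal up to a term of rank
at most one, so its determinant is $D\prod_ie_{a(i)}$.

Construct $s_1$ in the same way, with the same $M$ and with all $t_a=0$.
The two values of $b$ have the same parity, so the two products
$\prod_ie_{a(i)}$ have the same sign.  Proposition~\ref{prop:transport}
applies, by Lemma~\ref{lem:hypersurfaces}(2) for empty $\Gamma$, and gives
the first assertion.  The second follows from
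Lemma~\ref{lem:hypersurfaces}(1).
\end{proof}

\section{Rationality and monodromy means}\label{sec:rationality}

\begin{thm}[Rationality of Lefschetz pairings]\label{thm:rational}
Every Lefschetz pairing on a polarized variety over $k$ is a rational
number independent of $v$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:roots} with $r=1$ shows that
$\langle\beta_\pr,\beta_\pr\rangle\in R$ for every algebraic class $\beta$
of middle degree.  By bilinearity and Lemma~\ref{lem:primitive}, all
Lefschetz pairings lie in $R$.  In particular, the numbers $D$ and $c$ in
that proposition are units of $R$.  We must prove that $R=\Q$.

Let $r_1,\dots,r_j\in R$.  Taking products, we find one triple $(W,s,A)$ as
in \eqref{eq:ratio} for which all the classes $r_aA$ are algebraic.  Replace
it by its square.  Then $s$ and $(\dim W+s)/2$ are even, and
$\langle A,L^{-s}A\rangle>0$.  Apply Proposition~\ref{prop:roots} to the
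classes $r_aA\otimes1$ on $W\times\PP^s$.  By Lemma~\ref{lem:primitive},
\begin{equation}\label{eq:squares}
 1-\sum t_ar_a^2\in\Q_{>0}\,(R^\times)^2
 \qquad\text{for all small rational }t_a\ge0 .
\end{equation}
Consider the convex cone of elements $q_0-\sum q_ar_a^2$ with $q_0\in\Q$,
$q_a\in\Q_{\ge0}$ and $r_a\in R$.  By \eqref{eq:squares} with one term, it
contains all squares.  Since $4r=(r+1)^2-(r-1)^2$, it is the whole of $R$.
Given $x_1,\dots,x_j\in R$, write each of the elements $\pm x_a$ in this
form.  Then \eqref{eq:squares} gives
\begin{equation}\label{eq:near-one}
 1+\sum t_ax_a\in\Q^\times(R^\times)^2
 \qquad\text{for all rational }t_a\text{ with }|t_a|\text{ small}.
\end{equation}

Write a finite idele as $x=\nu(x)u$, with $\nu(x)\in\Q_{>0}$ and
$u\in\widehat\Z^\times$.  Let $\psi(x)$ be the image of $u$ in
$\Z_2^\times/\{\pm1\}\simeq\Z_2$.  Up to sign, $\psi$ is the Artin map of
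the cyclotomic $\Z_2$-extension of $\Q$.  We claim that
$\psi(R^\times)=0$.

Otherwise, choose $c\in R^\times$ for which $\psi(c)$ has the smallest
valuation, say $j-1$.  Let $E$ be the layer of degree $2^j$ of that
extension.  It is totally real.  Choose $\theta\in E$ close to $1$ at one
real place and close to $0$ at the others.  The rational polynomial
\[
 P(X)=\mathrm N_{E/\Q}(1-\theta+\theta X)
\]
is then coefficientwise close to $X$.  Apply \eqref{eq:near-one} to the
elements $c^{-1},1,c,\dots,c^{2^j-1}$.  We get
$P(c)/c\in\Q^\times(R^\times)^2$, whence $\psi(P(c)/c)\in2^j\Z_2$.  In
particular $P(c)$ is an idele.  It is the norm of the idele
$1-\theta+\theta c$ of $E$, so $\psi(P(c))\in2^j\Z_2$ by class field
theory.  Thus $\psi(c)\in2^j\Z_2$, a contradiction.

So every $x\in R^\times$ has $2$-adic component $x_2=\pm\nu(x)$.  Let
$r\in R$.  Since $1+tr$ is a unit for small $t$, the component $r_2$ is
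rational.  After subtracting it, we may assume $r_2=0$.  Then
$\nu(1+tr)=1$, so $1+tr_v$ is a $v$-adic unit for every $v$ and all
rational $t$ with $|t|$ small.  Such $t$ can be $v$-adically arbitrarily
large.  Hence $r_v=0$ for all $v$.
\end{proof}

We now pass to the fixed part of a family, by letting a polarization
approach the class of a fibre.  Such limits are familiar from the work of
de Cataldo--Migliorini \cite{dCM05}.

\begin{lem}[Division by a fibre class]\label{lem:division}
Let $g\colon W\to T$ be a morphism from a polarized variety $(W,h)$ to a
smooth projective curve, and let $f$ be the class of a fibre.  Let
$A\in H^{2d+2}(W)$ and $B\in H^{2\dim W-2d}(W)$ be algebraic.  Assume that
for each $\ell\ne p$ we can write $A=fa$ and $B=fb$ in $H^*_\ell(W)$.  Then
$\int_Wfab$ is rational and independent of $\ell$.
\end{lem}

\begin{proof}
Multiply $W$ by a projective space, and the class of smaller degree by a
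point, so that $\dim W=2d+1$.  Put $I=H^*_\ell(W)/\ker f$, with the perfect
pairing $\langle a,b\rangle_I=\int fab$.  The decomposition theorem gives
\[
 I=\bigoplus_jH^{-1}(T,{}^p\!R^jg_*\Q_\ell),\qquad
 \ker f/\operatorname{im}f=\bigoplus_jH^0(T,{}^p\!R^jg_*\Q_\ell).
\]
By relative hard Lefschetz \cite{BBD}, $h$ satisfies hard Lefschetz on both
spaces, with centres $2d$ and $2d+1$.

By Lemma~\ref{lem:primitive}, applied to $I$ and the varieties
$W\times\PP^j$, it suffices to treat $\langle a_\pr,b_\pr\rangle_I$.  The
expression
\[
 \Phi(x)=\langle A,L_{h+xf}^{-1}B\rangle
\]
is a rational function of $x$.  By Theorem~\ref{thm:rational}, its values at
positive integers are rational and independent of $\ell$.  So it lies in
$\Q(x)$ and is independent of $\ell$.  We show that $x\Phi(x)$ has the
value $\langle a_\pr,b_\pr\rangle_I$ at infinity.

If $b=hb'$ in $I$, then $L_{h+xf}^{-1}B=fb'$, which is orthogonal to $A$.
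By symmetry, we may assume that $a$ and $b$ are primitive in $I$.  Let
$\tilde b\in H^{2d}_\ell(W)$ lift $b$.  Then $h\tilde b\in\ker f$.  By hard
Lefschetz on $\ker f/\operatorname{im}f$, we can change the lift so that
$h\tilde b=fy$.  Write $y=y_\pr+hy'$ in $I$ and replace $\tilde b$ by
$\tilde b-fy'$.  Doing this on a basis, we obtain a linear lifting and an
endomorphism $\kappa$ of the primitive part of $I^{2d}$ with
$h\tilde b=f\kappa(b)$.  Hence
$\Phi(x)=\langle a,(\kappa+x)^{-1}b\rangle_I$, which proves the claim.
\end{proof}

In the next statement, weights refer to the Chow weight structure
\cite{Bo14,He11}.

\begin{prop}[Monodromy means]\label{prop:means}
Let $S\to T^\circ$ be a separated morphism of finite type to a smooth
connected $k$-curve.  Let $\cF\in\DM(S)$ have weight zero, and assume that
its realizations $\cF_\ell$ are locally acyclic over $T^\circ$.  Let
$b,b'\in T^\circ(k)$, and consider morphisms of motives
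\[
 z\colon\one\to R\Gamma_c(S_b,\cF),\qquad
 z'\colon R\Gamma(S_{b'},\cF)\to\one .
\]
Choose specializations of the geometric generic point $\bar\eta$ to $b$ and
$b'$.  Let $z_\ell\in H^0_c(S_{\bar\eta},\cF_\ell)$ be the image of $z$, and
let $z'_\ell$ be the linear form
\[
 H^0(S_{\bar\eta},\cF_\ell)\to H^0(S_{b'},R\Psi\cF_\ell)
 =H^0(S_{b'},\cF_\ell)\xrightarrow{z'}\Q_\ell .
\]
Then the function $\delta\mapsto z'_\ell(\delta z_\ell)$ on
$\Gal(\bar\eta/\eta)$ has a mean.  This mean is rational and independent of
$\ell\ne p$.
\end{prop}

\begin{proof}
Let $T$ be the smooth completion of $T^\circ$, and let $\pi\colon S\to T$
be the structure map.  The motive $\pi_!\cF$ has weights $\le0$, and
$\pi_*\cF$ has weights $\ge0$.  Hence $\pi_!\cF\to\pi_*\cF$ factors through
an object of weight zero.  It therefore factors through a finite sum of
motives $g_*\one(d)[2d]$, with $g\colon W\to T$ and $W$ connected, smooth
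and projective.  Our function is the sum of the contributions of these
terms, and we consider one of them.

The morphism $z$ gives a motivic cohomology class on $W_b$, whose Gysin
image is a class $A\in\mathrm{CH}^{d+1}(W)_\Q$.  Restriction to $b'$
followed by $z'$ gives a morphism $R\Gamma(W,\one(d)[2d])\to\one$, that is,
a class $B\in\mathrm{CH}_d(W)_\Q$.

By the decomposition theorem, $Rg_*\Q_\ell$ is a sum of shifts of punctual
sheaves and of middle extensions of irreducible local systems.  In
particular $H_\ell^{2d}(W_{\bar\eta})$ is semisimple, so the mean exists.
Only the constant summands have nonzero $H^2(T,-)$.  Thus $A=fa$, where
$a|_{W_{\bar\eta}}$ is the invariant component of the image of $z_\ell$.

As a linear form on $H^{2d}_\ell(W)$, the class $B$ is restriction to
$W_{\bar\eta}$ followed by the form induced by $z'_\ell$.  It vanishes on
$\ker f$, so it is divisible by $f$.  The mean equals $\int_WaB$, and
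Lemma~\ref{lem:division} applies.
\end{proof}

\section{Excursion operators and independence of
\texorpdfstring{$\ell$}{l}}\label{sec:excursion}

Let $\widetilde F/F$ be a finite Galois extension splitting $G$, and write
$\LG=\hG\rtimes\Gal(\widetilde F/F)$.  We are free to enlarge
$\widetilde F$.  Let $\cW$ be the Weil group of $F$, and put
$\Delta=\Gal(F^{\mathrm{sep}}/\widetilde Fk)\subset\cW$.

For a finite set $I$, a function
$f\in\Qb[\hG\backslash(\LG)^I/\hG]$ and $\gamma\in\cW^I$, there is an
excursion operator $S_{f,\gamma}$ on $\cA\otimes_\lambda\Qb_\ell$.  These
operators commute, and $\fH_\sigma$ is their generalized eigenspace with
eigenvalues $f(\sigma(\gamma))$ \cite[Sections~11--12]{VL18}.

\begin{prop}[Means of excursion operators]\label{prop:excursion}
Let $\cA_1,\dots,\cA_r$ be spaces of cusp forms for groups
$G_1,\dots,G_r$ split by $\widetilde F$.  Fix $I$, functions
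$f_1,\dots,f_r$ as above, and $\gamma\in\cW^I$.  The function
\[
 \delta\longmapsto
 S_{f_1,\gamma\delta}\otimes\dots\otimes S_{f_r,\gamma\delta}
\]
on $\Delta^I$ has a mean.  This mean lies in
$\End_{\Qb}(\cA_1\otimes\dots\otimes\cA_r)$ and is independent of
$\lambda$.
\end{prop}

\begin{proof}
First let $r=1$.  By linearity, we may assume that
$f(g)=\langle x',gx\rangle$ is a matrix coefficient of an irreducible
representation $V=\boxtimes_iV_i$, with $x$ and $x'$ nonzero and invariant
under the diagonal $\hG$.  Shrink $U$ so that it has an \'etale coordinate,
its normalization $\widetilde U$ in $\widetilde F$ is \'etale over it, and
$G$ is split over $\widetilde U$.

We recall the construction of $S_{f,\gamma}$.  Order $I$, and let
$\mathrm{Cht}\to U^I$ be the stack of iterated shtukas bounded by $V$,
modulo $\Xi$.  Over $\widetilde U^I$ it has a smooth morphism
\begin{equation}\label{eq:local-model}
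 \mathrm{Cht}\times_{U^I}\widetilde U^I\longrightarrow
 \widetilde U^I\times\prod_i[J\backslash\mathrm{Gr}_{V_i}],
\end{equation}
where $\mathrm{Gr}_{V_i}$ is a union of Schubert varieties of the split
group and $J$ is a jet group.  The coefficient sheaf is the pullback of the
exterior product of the Satake sheaves \cite[Sections~2, 4 and 12]{VL18}.
Its compactly supported cohomology in degree zero, in the limit over
Harder--Narasimhan truncations, is an ind-lisse sheaf $\mathcal H$ on
$U^I$.  The partial Frobenius morphisms give an action of $\cW^I$ on its
diagonal stalks.  These two facts are due to Xue \cite{Xue20}, for all
reductive groups.

Fix $u\in\widetilde U(k)$.  On the stalk below $(u,\dots,u)$, the operator
$S_{f,\gamma}$ is creation by $x$, followed by $\gamma$, followed by
annihilation by $x'$.  The element $\gamma$ itself acts in three steps.
Powers of the partial Frobenius morphisms move $(u,\dots,u)$ to a point $b$
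of $\widetilde U^I$.  One then transports along a path in
$\widetilde U_k^I$ from $b$ to a point $b'=(g_iu)$, with
$g_i\in\Gal(\widetilde F/F)$.  The last step is the descent isomorphism.
As $\gamma$ runs through its coset modulo $\Delta^I$, only the path
changes, and it runs through all paths from $b$ to $b'$.

Every step except transport along the path is motivic.  To see this, use
the motivic Satake equivalence \cite[Thm.~C]{RS21}.  It identifies the
tensor category generated by the intersection motives $\IC_\mu(j)$ with the
rational representations of Deligne's extension of $\mathbb G_m$ by $\hG$,
and it realizes to the $\ell$-adic equivalence for every $\ell$.  We check
the steps in turn.
\begin{enumerate}
\item The highest weights of $V_i$ have Schubert varieties of a common
dimension $d_i$, and $\sum d_i$ is even because $x\ne0$.  Let $\cF$ be the
pullback under \eqref{eq:local-model} of the exterior product of the Satake
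motives, twisted by $\frac12\sum d_i$; compare \cite{RS20}.  It realizes to
the coefficient sheaf.  It has weight zero, since $\IC_\mu[-d_\mu]$ is a
summand of a direct image from a Bott--Samelson resolution, and weights can
be checked \'etale locally.
\item The vectors $x$ and $x'$ are $\Qb$-linear combinations of morphisms
between the unit and the convolution of the Satake motives.  The unit is
supported on the discrete set of shtukas with trivial modification.  So
creation applied to a cusp form gives a motivic class with compact support.
Annihilation followed by evaluation at a point gives a motivic linear form
on cohomology without supports.
\item A partial Frobenius morphism is a universal homeomorphism.  On
coefficients, it acts by the canonical isomorphisms
$\mathrm{Frob}^*\IC_\mu\simeq\IC_\mu$, multiplied by a fixed power of
$\sqrt q$.  It also changes the order of the legs.  Over a $k$-point, two
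orders are compared by the commutativity constraint, which is motivic.
\item The descent isomorphism is induced by automorphisms of the split
group and by the action of the $g_i$ on $V_i$.  These automorphisms act on
the motivic Satake category and its fibre functor, compatibly with
realization.  The resulting action on $\hG$ is the one defining $\LG$.
\end{enumerate}
In the last item, the choice of a Galois-stable pinning for the given Borel
pair of $\hG$ is harmless.  Two such pinnings are conjugate under a
Galois-invariant element of the maximal torus.

Fix a cusp form and a point at which to evaluate.  We obtain $\Qb$-linear
combinations $z$ and $z'$ of morphisms as in
Proposition~\ref{prop:means}, on the fibres over $b$ and $b'$.  They do not
depend on $\lambda$, and they are defined on one truncation.  Raise the
level at a place outside $U$, which is compatible with excursion operators.
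We may then assume that this truncation is a separated scheme of finite
type \cite{Va04,AH21}.

Given $\lambda$ and $\lambda'$, the two realizations of $z$ lie in lisse
subsheaves of the respective sheaves $\mathcal H$.  Choose a curve
$T^\circ\subset\widetilde U^I_k$ through $b$ and $b'$ on which both
subsheaves have their full monodromy.  Let $S$ be the truncation over
$T^\circ$.  By smoothness of \eqref{eq:local-model}, the motive $\cF|_S$
satisfies the hypotheses of Proposition~\ref{prop:means}.  The linear form
$z'_\ell$ of that proposition is compatible with enlarging the truncation,
and it extends $z'$ along specialization.  Since $\mathcal H$ is ind-lisse,
it is the parallel transport of $z'$.  Thus the function in that
proposition is the chosen matrix entry of $S_{f,\gamma\delta}$.  This
proves the case $r=1$.

In general, use the same $u$, $b$, $b'$ and $T^\circ$ for all the groups.
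Take the fibre product of the schemes $S$ over $T^\circ$, and the exterior
products of the $\cF$, $z$ and $z'$.  This fibre product again has a smooth
morphism of the form \eqref{eq:local-model}, so the same argument applies.
\end{proof}

For each $\lambda$, we now fix an isomorphism $\Qb_\ell\simeq\C$ over
$\Qb$.

\begin{lem}[Reconstruction from means]\label{lem:reconstruction}
Let $\sigma,\sigma'\colon\cW\to\LG(\C)$ be homomorphisms over
$\Gal(\widetilde F/F)$ whose images have reductive Zariski closures.
Assume that $f\circ\sigma$ and $f\circ\sigma'$ have the same mean on
$\gamma\Delta^I$, for all $I$, $f$ and $\gamma$.  Then there is
$g\in\hG(\C)$ which conjugates the Zariski closure of
$\sigma(\gamma\Delta)$ to that of $\sigma'(\gamma\Delta)$ for every
$\gamma\in\cW$.
\end{lem}

\begin{proof}
Let $H_1\subset H$ be the closures of $\sigma(\Delta)$ and $\sigma(\cW)$.
The group $\cW/\Delta$ has a central subgroup of finite index, so the
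neutral component of $H/H_1$ is a central torus.  For a representation $V$
of $\LG$, let $P_V$ be the equivariant projector onto $V^{H_1}$, and put
\[
 u_{V,\gamma}=\sigma(\gamma)P_V\in\End(V).
\]
This is the mean of $\sigma$ on $\gamma\Delta$.

Choose a maximal compact subgroup of $\LG(\C)$ containing one of $H$, and
invariant Hermitian forms on all $V$.  Then $P_V$ is an orthogonal
projector.  On its image, $\sigma(\gamma)$ is the product of a unitary
operator and a commuting Hermitian operator.  Hence every $u_{V,\gamma}$ is
normal.  A finite tuple of normal operators is a critical point of the norm
on its $\hG$-orbit, so that orbit is closed \cite{KN79}.  The same holds
for the operators $u'_{V,\gamma}$ attached to $\sigma'$.

Let $\theta$ be a $\hG$-invariant multilinear form on
$\prod_{i=1}^n\End(V_i)$.  Its value on $(u_{V_i,\gamma_i})_i$ is one of the
given means.  Indeed, take $\gamma_0=1$ and
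\[
 f(g_0,\dots,g_n)=\theta(g_0^{-1}g_1,\dots,g_0^{-1}g_n).
\]
Thus all invariant polynomials agree on corresponding finite tuples for
$\sigma$ and $\sigma'$.  Their orbits are closed, so the tuples are
conjugate.  By noetherianity, one element $g$ conjugates all tuples at
once.

After this conjugation, $u_{V,\gamma}=u'_{V,\gamma}$ for all $V$ and
$\gamma$.  A reductive subgroup is the pointwise stabilizer of its
invariant vectors.  Taking $\gamma=1$ therefore gives $H_1=H_1'$.  For
general $\gamma$, we then get $\sigma(\gamma)^{-1}\sigma'(\gamma)\in H_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $\mathcal M\subset\End_{\Qb}(\cA\otimes\cA)$ be the algebra generated by
the means of Proposition~\ref{prop:excursion} with $r=2$.  It is
independent of $\lambda$.  Since means are linear combinations of values,
$\mathcal M$ is commutative and has a single generalized eigencharacter on
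each $\fH_\sigma\otimes\fH_\tau$.  This character records the means of the
parameter $(\sigma,\tau)$ for $G\times G$.

Suppose that a character occurs on $\fH_\sigma\otimes\fH_\sigma$ for
$\lambda$, and on $\fH_\tau\otimes\fH_{\tau'}$ for $\lambda'$; we allow
$\lambda'=\lambda$.  By Lemma~\ref{lem:reconstruction}, a conjugate of
$(\tau,\tau')$ takes values in the diagonal.  So $\tau$ and $\tau'$ are
conjugate.  Hence the set of characters occurring on the diagonal summands
is independent of $\lambda$, and these characters occur on no other
summand.

Let $e_\sigma$ be the projector onto $\fH_\sigma$.  We have shown that
\[
 \sum_\sigma e_\sigma\otimes e_\sigma
\]
is an idempotent of $\mathcal M$ independent of $\lambda$.  Contracting its
second factor with linear forms on $\End(\cA)$ gives the span of the
$e_\sigma$.  This span is therefore a subalgebra defined over $\Qb$ and
independent of $\lambda$.  Its primitive idempotents define the required
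spaces $\fH_i$.
\end{proof}

We recall the comparison isomorphism.  Let $\widehat\Pi_\lambda$ be the
pro-semisimple completion of $\Pi=\pi_1(U)$ over $\Qb_\ell\simeq\C$.  Its
group of components is $\Pi$.  By \cite[Thm.~1.4.1]{Dr18}, there is an
isomorphism $\widehat\Pi_\lambda\simeq\widehat\Pi_{\lambda'}$ over $\Pi$
which matches the images of all powers of Frobenius elements in the GIT
quotients by the conjugation action of the neutral components.  It is
unique up to conjugation by the neutral component.

Put $\widehat\cW_\lambda=\widehat\Pi_\lambda\times_{\widehat\Z}\Z$.  The
image of $\cW$ is Zariski dense in this group.  Every irreducible
representation of $\Pi$ is a constant twist of one with determinant of
finite order \cite[1.3.4]{De80}.  So every semisimple parameter extends
uniquely to $\widehat\cW_\lambda$.  Drinfeld's isomorphism identifies
$\widehat\cW_\lambda$ with $\widehat\cW_{\lambda'}$, and
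Theorem~\ref{main}(2) refers to these extensions.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
We may assume that $G$ splits over an extension unramified on $U$.  Let
$\Pi'\subset\Pi$ be an open subgroup with fixed field $F'$, and let $\tau$
be an irreducible $\lambda$-adic representation of $\Pi'$ with determinant
of finite order.  By \cite{LL02}, it comes from a cusp form on
$\operatorname{Res}_{F'/F}\mathrm{GL}_n$.  Part~(1) for this group gives a
summand whose $\lambda$-adic parameter corresponds to $\tau$.  Its
$\lambda'$-adic parameter corresponds to the companion $\tau'$ of $\tau$,
since both are determined by the Hecke eigenvalues.  The map
$\tau\mapsto\tau'$ is a bijection \cite{LL02}.

Consider $\fH_i$ together with finitely many of these summands.  Let
$\widetilde F$ be a common splitting field, Galois over $F$ and unramified
on $U$.  By Proposition~\ref{prop:excursion}, the two joint parameters, for
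$\lambda$ and $\lambda'$, have the same means.  The conjugating elements
provided by Lemma~\ref{lem:reconstruction} form a coset of an algebraic
subgroup of the product of the dual groups.  As the finite collection and
$\widetilde F$ grow, these cosets form an inverse system.  Its limit is
nonempty, by the descending chain condition for algebraic subgroups and
their cosets.

The representations $\tau$ are jointly faithful on $\widehat\Pi_\lambda$.
An element of the limit therefore gives an isomorphism
$\varphi\colon\widehat\Pi_\lambda\to\widehat\Pi_{\lambda'}$ over $\Pi$ such
that
\[
 \tau'\circ\varphi\simeq\tau\quad\text{for all }(\Pi',\tau),
\]
and such that $\sigma_{i,\lambda'}\circ\varphi$ is $\hG$-conjugate to
$\sigma_{i,\lambda}$ on $\widehat\cW_\lambda$.

It remains to identify $\varphi$.  Let $H$ be an algebraic quotient of
$\widehat\Pi_\lambda$, and let $\gamma\in H$.  The $H^\circ$-invariant
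functions on $\gamma H^\circ$ are spanned by the irreducible characters of
the group generated by $\gamma$ and $H^\circ$.  These are characters of
representations $\tau$ as above.  Since $\tau$ and $\tau'$ have the same
traces on powers of Frobenius elements, $\varphi$ matches their classes in
the GIT quotients.  By uniqueness, $\varphi$ is Drinfeld's isomorphism.
\end{proof}

\begin{rmk}[Motivic parameters]\label{rmk:motivic}
Drinfeld's unconditional definition of a motivic Langlands parameter
\cite[Section~6]{Dr18} uses representations whose Frobenius eigenvalues are
Weil numbers.  By Theorem~\ref{main}, the family
$(\sigma_{i,\lambda})_\lambda$ comes from one such parameter as soon as one
of its members satisfies this condition.  The condition concerns the
absolute values of Hecke eigenvalues and belongs to the Ramanujan--Arthur
conjectures.  We do not prove it here, and we do not construct Grothendieck
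motives realizing the parameters.
\end{rmk}

\begin{ex}[Frobenius classes do not suffice]\label{ex:so8}
The following example is well known.  Let
$\rho\colon\Pi\to\mathrm{SL}_3(\Qb_\ell)$ have Zariski dense image, and let
$\sigma\colon\Pi\to\mathrm{SO}_8(\Qb_\ell)$ be its adjoint representation.
Let $\sigma'$ be the conjugate of $\sigma$ by an element of $\mathrm O_8$ of
determinant $-1$.  Every $\sigma(\gamma)$ has the eigenvalue $1$, so its
semisimple part commutes with a reflection.  Hence $\sigma$ and $\sigma'$
have the same semisimple Frobenius classes in $\mathrm{SO}_8$.

On the other hand, $\sigma$ is irreducible, so its centralizer in
$\mathrm O_8$ is $\{\pm1\}\subset\mathrm{SO}_8$.  The two parameters are
therefore not conjugate under $\mathrm{SO}_8$.  Unramified Hecke operators
cannot distinguish $\fH_\sigma$ from $\fH_{\sigma'}$, and Frobenius classes
cannot say which of the two $\lambda'$-adic candidates corresponds to
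$\sigma$.  Theorem~\ref{main} shows that both the summands and their labels
are nevertheless independent of $\lambda$.
\end{ex}

\begin{thebibliography}{KKMS}
\bibitem[Anc21]{Anc21} G.~Ancona, \emph{Standard conjectures for abelian
fourfolds}, Invent. Math. 223 (2021).
\bibitem[And96]{An96} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle
des motifs}, Publ. Math. IH\'ES 83 (1996).
\bibitem[AH21]{AH21} E.~Arasteh Rad, U.~Hartl, \emph{Uniformizing the moduli
stacks of global $G$-shtukas}, Int. Math. Res. Not. (2021).
\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne,
\emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bla94]{Bl94} D.~Blasius, \emph{On multiplicities for
$\mathrm{SL}(n)$}, Israel J. Math. 88 (1994).
\bibitem[Bon14]{Bo14} M.~Bondarko, \emph{Weights for relative motives:
relation with mixed complexes of sheaves}, Int. Math. Res. Not. (2014).
\bibitem[CD12]{CD12} D.-C.~Cisinski, F.~D\'eglise, \emph{Mixed Weil
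cohomologies}, Adv. Math. 230 (2012).
\bibitem[CD16]{CD16} D.-C.~Cisinski, F.~D\'eglise, \emph{\'Etale motives},
Compos. Math. 152 (2016).
\bibitem[CD19]{CD19} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated
categories of mixed motives}, Springer, 2019.
\bibitem[dCM05]{dCM05} M.~de Cataldo, L.~Migliorini, \emph{The Hodge theory
of algebraic maps}, Ann. Sci. \'ENS 38 (2005).
\bibitem[Del80]{De80} P.~Deligne, \emph{La conjecture de Weil II}, Publ.
Math. IH\'ES 52 (1980).
\bibitem[Dri18]{Dr18} V.~Drinfeld, \emph{On the pro-semisimple completion of
the fundamental group of a smooth variety over a finite field}, Adv. Math.
327 (2018).
\bibitem[FL81]{FL81} W.~Fulton, R.~Lazarsfeld, \emph{On the connectedness of
degeneracy loci and special divisors}, Acta Math. 146 (1981).
\bibitem[Gab83]{Ga83} O.~Gabber, \emph{Sur la torsion dans la cohomologie
$l$-adique d'une vari\'et\'e}, C. R. Acad. Sci. Paris 297 (1983).
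\bibitem[GLR26]{GLR26} D.~Gaitsgory, K.~Lin, W.~Reeves, \emph{On the
excursion algebra}, arXiv:2602.11343.
\bibitem[GT05]{GT05} R.~Guralnick, P.~H.~Tiep, \emph{Decompositions of small
tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005).
\bibitem[H\'eb11]{He11} D.~H\'ebert, \emph{Structure de poids \`a la Bondarko
sur les motifs de Beilinson}, Compos. Math. 147 (2011).
\bibitem[Kat04]{Ka04} N.~Katz, \emph{Larsen's alternative, moments, and the
monodromy of Lefschetz pencils}, in Contributions to automorphic forms,
geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[KM74]{KM74} N.~Katz, W.~Messing, \emph{Some consequences of the
Riemann hypothesis for varieties over finite fields}, Invent. Math. 23
(1974).
\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat,
\emph{Toroidal embeddings I}, Lecture Notes in Math. 339, 1973.
\bibitem[KN79]{KN79} G.~Kempf, L.~Ness, \emph{The length of vectors in
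representation spaces}, in Lecture Notes in Math. 732, 1979.
\bibitem[Kle69]{Kl69} S.~Kleiman, \emph{Geometry on Grassmannians and
applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES
36 (1969).
\bibitem[LLa02]{LL02} L.~Lafforgue, \emph{Chtoucas de Drinfeld et
correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[VLa18a]{VL18} V.~Lafforgue, \emph{Chtoucas pour les groupes
r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc.
31 (2018).
\bibitem[VLa18b]{VLicm} V.~Lafforgue, \emph{Shtukas for reductive groups and
Langlands correspondence for function fields}, Proc. ICM 2018,
arXiv:1803.03791.
\bibitem[RS20]{RS20} T.~Richarz, J.~Scholbach, \emph{The intersection motive
of the moduli stack of shtukas}, Forum Math. Sigma 8 (2020).
\bibitem[RS21]{RS21} T.~Richarz, J.~Scholbach, \emph{The motivic Satake
equivalence}, Math. Ann. 380 (2021).
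\bibitem[Sch25]{Sch25} P.~Scholze, \emph{Geometrization of the local
Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[SGA7]{SGA7} P.~Deligne, N.~Katz, \emph{Groupes de monodromie en
g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.
\bibitem[Var04]{Va04} Y.~Varshavsky, \emph{Moduli spaces of principal
$F$-bundles}, Selecta Math. 10 (2004).
\bibitem[Xue20]{Xue20} C.~Xue, \emph{Smoothness of cohomology sheaves of
stacks of shtukas}, arXiv:2012.12833.
\end{thebibliography}
\end{document}
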